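\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\one}{\mathbf{1}}
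\newcommand{\norm}{\operatorname{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Av}{\operatorname{Av}}

\begin{document}

\title[Rationality of regularized theta lifts]{Rationality of regularized theta lifts over totally real fields in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bruinier's theta lift over a totally real field $F$ produces meromorphic modular forms on compact orthogonal Shimura varieties. We determine, in every dimension and at all real places at once, the constant by which the lift has to be multiplied so that a power of it is defined over $F$. It is given by partial derivatives of Shintani zeta functions. The proof computes the archimedean local heights of these varieties. Odd dimensions are reached through an identity between periods of Green functions for quadratic spaces of dimensions $2k+1$ and $4k$.
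\end{abstract}

\maketitle

\section{Introduction}

The regularized theta lift of Borcherds \cite{Bo} turns weakly holomorphic elliptic modular forms into meromorphic modular forms on orthogonal groups of signature $(n,2)$ over $\Q$. Its product expansion at a cusp shows how it has to be scaled in order to become algebraic. Howard and Madapusi Pera \cite{HM} used this to prove that, after multiplication by an elementary constant, a power of the lift is defined over $\Q$. Applications in arithmetic intersection theory depend on knowing this constant.

Bruinier \cite{Br} extended the lift to totally real fields $F\neq\Q$. His main theorem gives the weight, the divisor, and the Petersson norm of the lift. It has no counterpart of the product expansion, because the Shimura varieties have no cusps. Since the divisor is defined over $F$, some multiple of a power of the lift is defined over $F$ as well, but the theorem does not say which multiple. This is the origin of the undetermined constant in the CM value formula of Bruinier and Yang \cite[Theorem 1.1]{BY}. Global height formulas over totally real fields, such as those in \cite{Yu}, \cite{Qi}, \cite{Gu}, add up the contributions of all places and so do not determine the factor at a single real place.

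Here we find this factor for all $n\geq1$. The main point is the case of odd $n$. There the input has half-integral weight, and the factor depends on each term of the principal part separately.

To state the result, let $F$ have degree $d>1$ and real embeddings $\sigma_1,\dots,\sigma_d$, and write $x_j=\sigma_j(x)$. Let $(V,Q)$ be a quadratic space over $F$ of dimension $\ell=n+2$ and signature
\begin{equation}\label{sig}
((n,2),(n+2,0),\dots,(n+2,0)).
\end{equation}
Let $L\subset V$ be an even $\calO_F$-lattice, and let $X$ be the Shimura variety of $V$ for a neat level which fixes $L$ and acts trivially on $L'/L$. It is projective over $F$. Its complex fibre $X_j$ at $\sigma_j$ is a Shimura variety of the same kind, with the indefinite place moved to $\sigma_j$.

A harmonic Whittaker form is a finite sum $f=\sum c(m,\mu)f_{m,\mu}$ of standard functions indexed by $\mu\in L'/L$ and totally positive $m\in F$. It is weakly holomorphic if and only if $\sum c(m,\mu)a(m,\mu)=0$ for the coefficients $a(m,\mu)$ of every Hilbert cusp form of parallel weight $1+n/2$ for the Weil representation of $L$, see \cite[Section 4]{Br}. Let $Z(f)=\sum c(m,\mu)Z(m,\mu)$ be the associated special divisor, and let $\Phi_j(f)$ be the regularized theta lift on $X_j$. Put $B(f)=\sum c(m,\mu)B(m,\mu)$, where $B(m,\mu)\in\Q$ are the coefficients of the Eisenstein series of that weight. For weakly holomorphic $f$ with integral coefficients, \cite[Theorem 6.8]{Br} provides a meromorphic modular form $\Psi(f)$ on $X_1$ of weight $-B(f)$, with divisor $Z(f)$ and a multiplier system of finite order, such that $-\log\|\Psi(f)\|^2=\Phi_1(f)$.

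Let $\calL\subset\R^d$ be the $\Q$-span of the vectors $(\log|\alpha_j|)_j$ for $\alpha\in F^\times$. We write $\equiv$ for congruence modulo $\calL$, and we embed $\R$ diagonally in $\R^d$. Let $k\geq1$, and let $\chi$ be a Hecke character with $\chi^2=1$ whose real components are all $\sgn^k$. Choose a Shintani domain $D$ for the totally positive units, integral ideals $\fa$ representing the narrow ideal classes, and a prime $\fp$ of degree one and large norm $p$. The series
\begin{equation}\label{Lp}
L_\fp(s_1,\dots,s_d)=\sum_{\fa}\norm(\fa)^{k-1}\sum_{\xi\in D\cap\fa^{-1}}\chi(\xi\fa)\,(1-p\,\one_{\fp\mid\xi\fa})\,\xi_1^{-s_1}\cdots\xi_d^{-s_d}
\end{equation}
continues to an entire function, whose value at $(1-k,\dots,1-k)$ is $(1-\chi(\fp)p^k)L(1-k,\chi)\neq0$. With $H_r=1+\frac12+\dots+\frac1r$ and $H_0=0$ we put
\begin{equation}\label{Lambda}
\Lambda(k,\chi)=\frac{\nabla L_\fp}{L_\fp}(1-k,\dots,1-k)+\frac12H_{k-1}\in\R^d/\calL.
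\end{equation}
This class does not depend on the choices (Lemma \ref{lem:shintani}). Let $\chi_V=(\,\cdot\,,(-1)^{\ell(\ell-1)/2}\det V)$, where $\det V$ is the Gram determinant. For odd $n$ let $\chi_m=(\,\cdot\,,(-1)^{(n+1)/2}\,2m\det V)$. Define
\[
\Lambda_m=\begin{cases}
\Lambda(\frac n2+1,\chi_V),& n\text{ even},\\[2pt]
2\Lambda(n+1,1)-\Lambda(\frac{n+1}2,\chi_m),& n\text{ odd},
\end{cases}
\]
and let $\gamma$ be Euler's constant. Our main result is proved in Section \ref{sect:main}.

\begin{theorem}\label{thm:main}
Let $n\geq1$, and let $f$ be a weakly holomorphic Whittaker form with integral coefficients. For $C\in\R^d$ the following are equivalent.
\begin{enumerate}
\item[(i)] There are an integer $N>0$ and a meromorphic modular form $\Psi$ on $X$, defined over $F$, of weight $-NB(f)$ and with divisor $NZ(f)$, such that
\[
-\log\|\Psi\|^2=N\big(\Phi_j(f)+C_j\big)\quad\text{on $X_j$ for }j=1,\dots,d.
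\]
\item[(ii)] We have
\[
C\equiv\sum_{m,\mu}c(m,\mu)B(m,\mu)\Big(\gamma-\frac2n+2\Lambda_m\Big).
\]
\end{enumerate}
\end{theorem}

The form $\Psi(f)$ is unique up to a constant of modulus one on each component of $X_1$. So for $C$ as in (ii) and a suitable choice of these constants, a power of $e^{-C_1/2}\Psi(f)$ is defined over $F$. This extends the generic fibre part of \cite[Theorem A]{HM} to all totally real fields. We do not bound $N$, and we do not determine the vertical part of the divisor of $\Psi$ on an integral model.

Theorem \ref{thm:main} follows from a formula for the archimedean local heights of $X$ with respect to the bundle of modular forms of weight one. After division by the degree of $X$ they form a vector $h(V)\in\R^d/\calL$, see Section \ref{sect:heights}.

\begin{theorem}\label{thm:height}
For every $V$ of signature \eqref{sig} and dimension $\ell\geq2$ we have
\[
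h(V)\equiv-2\sum_{0<i<\ell/2}\Lambda(2i,1)-\begin{cases}\Lambda(\ell/2,\chi_V),&\ell\text{ even},\\0,&\ell\text{ odd}.\end{cases}
\]
\end{theorem}

The sum of the coordinates has the shape predicted by Maillot and R\"ossler \cite{MR} and known for $F=\Q$ from H\"ormann's work \cite{Ho}. The idea of splitting the derivative of an $L$-function into contributions of the real places is due to Shintani and Yoshida, who conjectured that for $k=1$ the pieces are logarithms of CM periods, see \cite{Yo}, \cite{Ka}.

We prove Theorem \ref{thm:height} by induction on the dimension, as in \cite{Ho}. For even $\ell$ we restrict a Borcherds product over $\Q$ to $X$, as is done for CM points in \cite{BKY}, and integrate its logarithm by the method of Kudla \cite{Ku2}. This calls for the derivative of a Hilbert Eisenstein series in the direction of one real place. The obvious definition is not invariant under units, but a substitute exists on the diagonal (Theorem \ref{thm:eis}). Its construction draws on Sczech's rational cocycle \cite{Sc} and is close in spirit to the transgression forms of \cite{BCG}.

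That construction needs a sum over a lattice and is not available in half-integral weight. For $\ell=2k+1$ we instead embed a hyperplane of $V$ into a second space, of dimension $4k$. We show that the periods of suitable Green functions over the common Shimura subvariety agree up to a factor $2$ (Theorem \ref{thm:transfer}). The identity of divisor sums behind this is the one used by Kohnen and Zagier \cite{KZ} to compute the Shimura lift of a theta function times an Eisenstein series.

Sections \ref{sect:shim} and \ref{sect:shintani} introduce the heights and the Shintani constants. Section \ref{sect:eis} treats the Eisenstein series, and Sections \ref{sect:even} and \ref{sect:odd} contain the two induction steps. In Section \ref{sect:main} we deduce the theorems above and the modularity of a generating series of metrized line bundles.

\section{Shimura varieties and local heights}\label{sect:shim}

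\subsection{Canonical models}\label{sect:models}

Let $V$ have signature \eqref{sig} with $n\geq0$. Let $V^{(j)}$ be the space with $V^{(j)}(\hat F)=V(\hat F)$ which has signature $(n,2)$ at $\sigma_j$ and is positive definite at the other real places. Let $\D_j$ be its space of oriented negative planes.

For neat $K\subset\SO(V)(\hat F)$ let $X=X_V$ be the canonical model of the Shimura variety of $\SO(V)$, and let $\omega$ be the canonical model of the bundle of modular forms of weight one. We regard $X$ as a smooth projective scheme over $F$ by means of $\sigma_1$. For $n=0$ the reflex field is a CM extension of $F$. The variety for $\GSpin(V)$ used in \cite{Br} is a finite cover of $X$ over $F$, and its special divisors and Green functions are pulled back from $X$. By pulling back and taking norms we may use either group.

The theorems on conjugates of Shimura varieties and of automorphic vector bundles \cite[Chapters II and III]{Mi}, see also \cite[Section 7]{BY}, identify the fibre of $X$ at $\sigma_j$ with
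\[
X_j=\SO(V^{(j)})(F)\bs\D_j\times\SO(V)(\hat F)/K,
\]
and $\omega$ with the tautological bundle of isotropic lines. These identifications are functorial. Thus Hecke translations and the morphisms induced by subspaces, isogenies, and restriction of scalars are defined over $F$, together with the corresponding maps of line bundles, and on $X_j$ they are given by the same construction for $V^{(j)}$. On every $X_j$ we give $\omega$ the Petersson metric $\|Z\|^2=-\frac12(Z,\bar Z)$.

Hecke translations permute the geometric components over the reflex field transitively, through an abelian group. For $n\geq1$ the reciprocity law for components shows that $X$ is irreducible over $F$.

\subsection{Heights}\label{sect:heights}

Let $Y$ be a variety of dimension $e$ over $F$ with a finite map to $X$. Degrees are taken with respect to $\omega$. For functions $g_j$ on the fibres $Y_j$, we let $\Av_Yg\in\R^d$ be the vector of their means with respect to $c_1(\omega)^e$.

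The Deligne pairing of $e+1$ copies of $\omega|_Y$ is a line over $F$ with a norm at each $\sigma_j$, see \cite[Section 1]{Zh}. If $u$ is a generator, we put
\[
h(Y)=-(\deg Y)^{-1}(\log\|u\|_j)_j\in\R^d/\calL.
\]
It does not change under finite covers. For a non-zero rational section $\Psi$ of $\omega^w$ on $Y$ with divisor $\sum n_iZ_i$, the inductive definition of the norm gives
\begin{equation}\label{induction}
-\Av_Y\log\|\Psi\|\equiv w\,h(Y)-\sum_in_i\frac{\deg Z_i}{\deg Y}\,h(Z_i).
\end{equation}
For $e=0$ the sum is empty. For $e>0$ the coefficients of the $h(Z_i)$ add up to $w$.

If $Y$ is a scheme over a finite extension $F'$ of $F$, the same definition gives a height $h(Y/F')$ in $\R^{\operatorname{Hom}(F',\C)}/\calL_{F'}$, where $\calL_{F'}$ is the $\Q$-span of $\log|F'^\times|$. Formula \eqref{induction} holds in this group too.

\begin{lemma}\label{lem:height}
All irreducible components $Y$ of $X_V$, at all levels, have the same height $h(V)$. If $Y$ is a scheme over $F'$, then $h(Y/F')$ is the image of $h(V)$. Multiplying $Q$ by a totally positive $\alpha\in F$ does not change $h(V)$.
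\end{lemma}

\begin{proof}
The first claim holds because Hecke translations are isometries. For the second we may assume that $F'$ is the full field of constants of $Y$, since the height over a subfield is obtained by averaging. Every automorphism of $F'$ over the reflex field is induced by a Hecke translation and therefore fixes $h(Y/F')$. A fixed vector of a finite group acting on a $\Q$-vector space equals its average, so $h(Y/F')$ comes from the reflex field. For $n=0$ it comes from $F$, since complex conjugate embeddings give the same norm. Finally, scaling $Q$ by $\alpha$ changes $h(V)$ by $-\frac{n+1}2(\log\alpha_j)_j\in\calL$.
\end{proof}

\subsection{Green functions}\label{sect:green}

Let $n\geq1$. Let $m\in F$ be totally positive, and let $\varphi\in S(V(\hat F))^K$ have rational values. The special divisor $Z(m,\varphi)$ is defined over $F$. Its pull-back to $\D_j\times\{h\}$ is the sum of the divisors $\{z\perp\lambda\}$ with multiplicities $\varphi(h^{-1}\lambda)$, for $\lambda\in V^{(j)}$ with $Q(\lambda)=m$. Its components are finite images of components of Shimura varieties for $V_m$, the orthogonal complement in $V$ of a vector of norm $m$. We put $w(m,\varphi)=\deg Z(m,\varphi)/\deg X$. For the characteristic function of $\mu+\hat L$ this is $-B(m,\mu)$ by \cite[Remark 6.5]{Br}.

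We recall some results of \cite[Section 5]{Br}, writing $n/2+2s$ for the parameter used there. Let $\lambda_z$ be the projection of $\lambda$ to $z$, and put
\begin{align}
g_s(R)&=\frac{\Gamma(\frac n2+s)}{\Gamma(\frac n2+1+2s)}(1+R)^{-\frac n2-s}\,{}_2F_1\Big(\frac n2+s,1+s;\frac n2+1+2s;\frac1{1+R}\Big),\label{gs}\\
\Phi_j(m,\varphi,s)&=\sum_{Q(\lambda)=m}\varphi(h^{-1}\lambda)\,g_s\big(-Q(\lambda_z)/m_j\big).\nonumber
\end{align}
We have $g_0(R)=\int_{1+R}^\infty u^{-n/2}(u-1)^{-1}du$. The series converges for $s>0$. Up to a locally finite sum of cut-off terms with logarithmic singularities, it is a meromorphic function of $s$ with values in $C(X_j)$. At $s=0$ it has a simple pole with residue $w(m,\varphi)$. The constant term $\Phi_j(m,\varphi)$ is a logarithmic Green function for $Z(m,\varphi)$ with constant Laplacian, and $\Phi_j(f)$ is the corresponding linear combination. By the spectral expansion \cite[Theorem 5.8]{Br}, the mean of $\Phi_j(m,\varphi,s)$ is $w(m,\varphi)/\big(s\,\Gamma(1+s)(1+2s/n)\big)$. Hence
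\begin{equation}\label{mean}
\Av_X\Phi(m,\varphi)=w(m,\varphi)(\gamma-2/n).
\end{equation}

\begin{proposition}\label{prop:constant}
Let $Z=\sum c_iZ(m_i,\varphi_i)$ with $c_i\in\Q$, and let $\Phi$ and $w$ be the corresponding combinations of the $\Phi(m_i,\varphi_i)$ and $w(m_i,\varphi_i)$. Assume that $Z=w\,\omega$ in $\Pic(X_1)_\Q$. Let $C\in\R^d$. There are $N>0$ and a rational section $\Psi$ of $\omega^{Nw}$ over $F$ with divisor $NZ$ and $-\log\|\Psi\|^2=N(\Phi+C)$ if and only if
\[
C\equiv-\Av_X\Phi+2\sum_ic_i\,w(m_i,\varphi_i)\big(h(V)-h(V_{m_i})\big).
\]
\end{proposition}

\begin{proof}
The condition is necessary by \eqref{induction}. Conversely, $\Pic(X)\to\Pic(X_1)$ is injective, so there is a section $\Psi_0$ over $F$ with divisor $NZ$ for some $N$. The function $-\log\|\Psi_0\|^2-N\Phi$ is smooth with constant Laplacian, hence locally constant. We view it as an element of $\R^{\operatorname{Hom}(F',\C)}$, where $F'$ is the field of constants of $X$. By \eqref{induction} over $F'$ and Lemma \ref{lem:height}, it is congruent to $NC$ modulo $\calL_{F'}$. Here we use that a divisor defined over $F$ has the same degree on all geometric components, so that \eqref{mean} holds on each of them. Now multiply a power of $\Psi_0$ by a suitable element of $F'^\times$.
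\end{proof}

\section{Shintani zeta functions}\label{sect:shintani}

Let $U_+$ be the group of totally positive units. By a \emph{fan} we mean a $U_+$-invariant simplicial fan with support $\R_{>0}^d$ and finitely many orbits of cones, together with an equivariant choice of totally positive generators in $F$. One is obtained by barycentric subdivision of the boundary of the convex hull of the totally positive integers. For $U\subset U_+$ of finite index let $D$ be a union of representatives for the $U$-orbits of open cones.

Fix $k$ and $\chi$ as in the introduction. Let $\fp$ be a prime of degree one above a prime $p$ which is unramified in $F$ and for $\chi$, such that all generators are units at $p$. Put $\calO_p=\calO_F\otimes\Z_p$ and $\psi_p=\one_{\calO_p}-p\one_{\fp\calO_p}$. Let $\mathcal S_\fp$ be the space of $\Q$-valued Schwartz functions on $\hat F$ with component $\psi_p$ at $p$. For $\psi\in\mathcal S_\fp$ invariant under $U$ we consider
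\[
\zeta(\mathbf s,\psi,D)=\sum_{\xi\in D\cap F}\psi(\xi)\,\xi_1^{-s_1}\cdots\xi_d^{-s_d}.
\]

The following argument goes back to \cite{Sh} and \cite{CN}. Let $\mathcal C$ be an open simplicial cone whose generators $a$ are totally positive units at $p$. The function $\psi$ has mean zero along each line parallel to a generator. So the series $\sum_{\xi\in\mathcal C}\psi(\xi)e^{-\tr\xi Y}$ has no poles along $\tr(aY)=0$. It is therefore smooth and rapidly decreasing on $\R^d_{\geq0}$, and $\zeta(\mathbf s,\psi,\mathcal C)$ is entire. The value at $\mathbf s=1-k$ is obtained by applying $\norm(-\partial_Y)^{k-1}$ at $Y=0$, and it is rational. We put
\[
\zeta(\psi)=\frac{\zeta(1-k,\psi,D)}{[U_+:U]}\in\Q,\qquad\zeta'(\psi)=\frac{\nabla\zeta(1-k,\psi,D)}{[U_+:U]}\in\R^d/\calL.
\]
For $t\in\hat F^\times$ let $\psi_t(\xi)=\chi(t)|t|^{k-1}\psi(t^{-1}\xi)$.

\begin{lemma}\label{lem:shintani}
The class \eqref{Lambda} does not depend on the choices. Let $\psi\in\mathcal S_\fp$, and let $t$ run through representatives, trivial at $p$, for a narrow ray class group whose level subgroup fixes $\psi$ and $\chi$. Then
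\[
\sum_t\zeta'(\psi_t)\equiv\Big(\Lambda(k,\chi)-\frac12H_{k-1}\Big)\sum_t\zeta(\psi_t).
\]
\end{lemma}

\begin{proof}
Replacing a cone $\mathcal C$ by $\eps\mathcal C$ with $\eps\in U$ does not change the value at $1-k$, and changes the gradient by a rational multiple of $(\log\eps_j)_j$. So for a given fan, $\zeta(\psi)$ and $\zeta'(\psi)$ do not depend on $D$ or $U$.

To compare two fans, consider the complex of oriented simplices whose vertices are the totally positive units at $p$. It is a free resolution of $\Z$ over $\Z[U]$. Send a $(d-1)$-simplex with cone $\mathcal C$ to the function $\lim_{\delta\downarrow0}\one_{\mathcal C}(\xi+(\delta,0,\dots,0))$, multiplied by the sign of its determinant, cf.\ \cite{CDG}. This map is equivariant. It kills boundaries, because $(1,0,\dots,0)$ lies in no rational hyperplane. The top-dimensional simplices of either fan, taken modulo $U$, represent the positive generator of $H_{d-1}(U,\Z)$. Hence $\one_D-\one_{D'}$ is an integral combination of functions $\one_{\eps\mathcal C}-\one_{\mathcal C}$ with $\mathcal C$ as above. So $\zeta(\psi)$ and $\zeta'(\psi)$ do not depend on the fan.

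Apply this to the multiples of a fan by totally positive units at $p$. It follows that $\zeta(\psi_t)$ and $\zeta'(\psi_t)$ depend only on the ray class of $t$. Their means over $t$ are thus $\Q$-linear functionals on $\mathcal S_\fp$ which are invariant under all $\psi\mapsto\psi_t$ with $t$ trivial at $p$. The coinvariants have dimension at most one, by the uniqueness of Tate's local zeta distributions. So the second mean is the first one times a fixed element of $\R^d/\calL$.

To identify this element, take $\psi_v=\one_{\calO_v}$ at the places $v\nmid p$ where $\chi$ is unramified, and $\psi_v=\chi_v\one_{\calO_v^\times}$ at the ramified places. Then $\sum_t\zeta(\mathbf s,\psi_t,D)$ is the series \eqref{Lp}. Finally, let $\fp'$ be a second prime, above $p'\ne p$, and replace the component of this $\psi$ at $p'$ by $\psi_{p'}$. The result lies in $\mathcal S_\fp\cap\mathcal S_{\fp'}$, and its first mean is multiplied by $1-\chi(\fp')p'^k\neq0$. So both primes give the same class.
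\end{proof}

\section{Eisenstein series}\label{sect:eis}

We keep $k,\chi,\fp$ and the fan. Choose a second prime $\fp'$ of degree one, above a prime $p'\neq p$ which is unramified in $F$ and for $\chi$. We require that for each $d$-dimensional cone the basis dual to its generators under the trace form consists of units at $p'$.

For $g$ on $\R^d$ put $\hat g(\xi)=\int g(y)e(-\tr\xi y)\,dy$, where $e(u)=e^{2\pi iu}$. For $\phi\in S(\hat F^2)$ we normalize the partial Fourier transform by
\[
\sum_{y\in F}\phi(x,y)g(y)=\sum_{\xi\in F}\hat\phi(x,\xi)\hat g(\xi).
\]
Let $\phi^0\in S(\hat F^2)$ be such that $\hat\phi^0$ has rational values and has the components
\begin{equation}\label{components}
\one_{\calO_p}(x)\,\psi_p(\xi)\ \text{ at }p,\qquad\one_{\calO_{p'}}(x)\,\one_{\fp'^{-1}\calO_{p'}\smallsetminus\calO_{p'}}(\xi)\ \text{ at }p'.
\end{equation}
Put $\phi(x,y)=\sum_t\chi(t)|t|^k\phi^0(tx,ty)$. Here $t$ runs through representatives, trivial at $pp'$, for a narrow ray class group whose level subgroup fixes $\phi^0$ and $\chi$. Let $U$ be the group of totally positive units in the level subgroup. Then $\psi=\hat\phi(0,\cdot)$ equals $\sum_t\psi^0_t$, where $\psi^0=\hat\phi^0(0,\cdot)\in\mathcal S_\fp$. We put $b_0=\zeta(1-k,\psi,D)\in\Q$.

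Let $a^{(1)},\dots,a^{(d)}$ generate a cone of the fan. At $p$ the function $\phi$ is supported on $y\in\fp^{-1}\calO_p\smallsetminus\calO_p$. Together with \eqref{components} this gives, for $x,y\in F$ and $\xi=\sum\xi^{(i)}a^{(i)}\in F$ with $\xi^{(i)}\in\Q$,
\begin{equation}\label{support}
\phi(x,y)\neq0\ \Rightarrow\ \prod_i\tr(a^{(i)}y)\neq0,\qquad\hat\phi(x,\xi)\neq0\ \Rightarrow\ \prod_i\xi^{(i)}\neq0.
\end{equation}

Let $\tau=u+iv$ lie in the upper half plane, and put $q=e(\tau)$ and $c_k=(-2\pi i)^k/\Gamma(k)$. Writing $w=x\tau+y\in\C^d$, we define by analytic continuation
\[
E_j(\tau)=c_k^{-d}\,v\sum_{(x,y)\in F^2/U}\phi(x,y)\norm(w)^{-k}\frac{w_j}{\bar w_j}\,|\norm(w)|^{-2s}\Big|_{s=0}.
\]
This is the diagonal restriction of a Hilbert Eisenstein series of weight $k-2$ at $\sigma_j$ and weight $k$ at the other places. Let $\mathsf L=-2iv^2\partial/\partial\bar\tau$ be the lowering operator, and fix a representative of $\Lambda(k,\chi)$.

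\begin{theorem}\label{thm:eis}
There are smooth functions $\calE_1,\dots,\calE_d$ of weight $kd$ for some $\Gamma(M)\subset\SL_2(\Z)$, of moderate growth at all cusps, such that $\mathsf L\calE_j=E_j$ and
\[
\calE_j=b_0\big(\log v+\log\pi+\gamma-2\Lambda(k,\chi)_j\big)+\sum_{\nu\geq0}a_j(\nu)q^\nu+\sum_\nu r_j(\nu,v)q^\nu.
\]
Here $\nu\in\frac1M\Z$, each vector $(a_j(\nu))_j$ belongs to $\calL$, and $\sum_{\nu\leq\nu_0}e^{|\nu|}|r_j(\nu,v)|\to0$ as $v\to\infty$ for every $\nu_0$.
\end{theorem}

The proof occupies the rest of this section.

\subsection{A summation method}

For a $d$-dimensional cone of the fan we use the coordinates $t_i=\tr(a^{(i)}w)$ on $\C^d$. We call a function \emph{tame} if it is a finite sum of products
\[
G^\circ(w)\,(\log\|w\|)^{e_0}\,t_1^{-e_1}\cdots t_d^{-e_d},\qquad e_i\in\Z_{\geq0},
\]
where $G^\circ$ is smooth on $\C^d\smallsetminus\{0\}$ and homogeneous under positive dilations. Different summands may belong to different cones. Let $\varrho\in C_c^\infty(\C^d)$ be $1$ near $0$. For tame $G$, $x\in F$, and $z\in\C^d$ put
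\[
S(G;x,z)=c_k^{-d}\lim_{T\to\infty}\sum_{y\in F}\phi(x,y)\,G(y+z)\,\varrho\big((y+z)/T\big).
\]
We assume that there is a $\delta\in(0,1]$ such that $|t_i(y+z)|\geq\delta$ for all terms and all the coordinates involved in $G$. By \eqref{support} this holds with $\delta\gg\min(1,v)$ for $z=x\tau$, and with $\delta\gg1$ for $x=0$ and $z\in i\R^d$.

\begin{lemma}\label{lem:sum}
The limit exists, does not depend on $\varrho$, and is smooth in $z$. It commutes with differentiation in $z$ and in parameters of $G$. For every $A$ there is an $A'$ such that the sums are $O(\delta^{-A'}(1+\|\Im z\|)^{-A})$, uniformly in $x$ and $T\geq1$. For $\eps\in U$ we have $S(G(\eps\,\cdot);x,z)=S(G;\eps x,\eps z)$.
\end{lemma}

\begin{proof}
Consider one summand of $G$, and cut it off smoothly where some $|t_i|<\delta$. This does not change the sum. A derivative of $G(w)\varrho(w/T)$ of order $r$ in each $\Re t_i$ is then
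\[
O\Big(\delta^{-A'}(1+\|w\|)^{A_0}\prod_i(1+|t_i|)^{-r}\Big),
\]
uniformly in $T$, with $A_0$ independent of $r$. Apply Poisson summation in $y$ and integrate by parts $r$ times in each $\Re t_i$. This produces the factor $\prod_i(2\pi i\xi^{(i)})^{-r}$, which is summable over the support of $\hat\phi$ by \eqref{support}. For large $r$ we obtain the bound, and dominated convergence gives a limit in which $\varrho$ no longer occurs. The same argument applies to derivatives. The last claim follows from the independence of $\varrho$ and the $U$-invariance of $\phi$.
\end{proof}

We write $S(G)=\sum_xS(G;x,x\tau)$. This function of $\tau$ vanishes if $G$ is a \emph{coboundary}, that is, a finite sum of terms $G'(\eps w)-G'(w)$ with $G'$ tame and $\eps\in U$.

\subsection{The kernel function}

On $\C^d$ consider the holomorphic form
\[
\eta=\frac{\Gamma(kd)}{\Gamma(k)^d}\norm(b)^{k-1}\sum_j(-1)^{j-1}b_j\,db_1\wedge\dots\widehat{db_j}\dots\wedge db_d.
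\]
It is $U$-invariant and has integral $1$ over the standard simplex. Let $\calA\subset\R^d_{>0}$ be the union of the simplices spanned by the generators of the cones, oriented by $\eta$. Let $\calD$ be the sum of the $(d-1)$-simplices belonging to $D$. Since $U\bs\calA$ is a closed manifold, we can write $\partial\calD=\sum_{\eps\in U}(\eps-1)\calB_\eps$ with finitely many non-zero simplicial chains $\calB_\eps$.

Choose a smooth function $\kappa\geq0$ on $[0,1]$ which vanishes near $0$ and is positive on $[1/d,1]$. Define $\rho(w)$ in the standard simplex by normalizing the vector with entries $\kappa(|w_j|^2/\|w\|^2)$ to have sum $1$. For $\theta\in I=[0,1]$ and a point $a=\sum r_ia^{(i)}$ of $\calA$ with barycentric coordinates $r_i$, put
\[
b(\theta,a,w)=(1-\theta)\Big(\frac{\rho_j(aw)}{w_j}\Big)_j+\theta\sum_i\frac{r_i\,a^{(i)}}{\tr(a^{(i)}w)}.
\]
Then $\tr(bw)=1$ and $b(\theta,\eps a,w)=\eps\,b(\theta,a,\eps w)$. Moreover, $b$ is homogeneous of degree $-1$ in $w$ under $\C^\times$. For fixed $w$ the map $b$ takes values in a complex hyperplane, so $b^*\eta$ is a closed form on $I\times\calA$. We define the tame functions
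\[
G_0=\int_{\{0\}\times\calD}b^*\eta,\qquad R_D=\int_{\{1\}\times\calD}b^*\eta,\qquad\Xi_\eps=\int_{I\times\calB_\eps}b^*\eta.
\]
They are homogeneous of degree $-kd$ under $\C^\times$. By Stokes' theorem,
\begin{equation}\label{stokes}
R_D(w)-G_0(w)=\sum_\eps\big(\Xi_\eps(\eps w)-\Xi_\eps(w)\big).
\end{equation}

We have $G_0=\beta(w)\norm(w)^{-k}$, where $\beta(w)$ is the integral over $\calD$ of the pull-back of $\eta$ under $a\mapsto\rho(aw)$. It vanishes unless $|w_j|\asymp\|w\|$ for all $j$. The self-map of the standard simplex defined by $\kappa$ preserves every face and so has degree one. Hence
\begin{equation}\label{partition}
\sum_{\eps\in U}\beta(\eps w)=1\qquad\text{if }\norm(w)\neq0.
\end{equation}
Inserting $|\norm(w)|^{-2s}$ and using Lemma \ref{lem:sum} to continue from large $s$, we find
\begin{equation}\label{Ej}
E_j=v\,S(G_0\,w_j/\bar w_j).
\end{equation}

The function $R_D$ is a sum of rational functions $R_{\mathcal C}$ over the $d$-dimensional cones in $D$. For real $w$ with all $t_i>0$, the map $b(1,\cdot,w)$ parametrizes the slice $\tr(\xi w)=1$ of $\mathcal C$. Thus $R_{\mathcal C}(w)=\Gamma(k)^{-d}\int_{\mathcal C}\norm(\xi)^{k-1}e^{-\tr\xi w}d\xi$. Poisson summation gives
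\begin{equation}\label{cone}
S(R_{\mathcal C};x,z)=\sum_{\xi\in\mathcal C}\hat\phi(x,\xi)\norm(\xi)^{k-1}e(\tr\xi z)\qquad\text{if all }\Im t_i(z)>0.
\end{equation}
In particular $S(G_0;0,0)=S(R_D;0,0)=b_0$. So \eqref{Ej} shows that $E_j=b_0v+o(1)$ as $v\to\infty$.

\begin{lemma}\label{lem:rational}
For $x\neq0$ the function $S(R_D;x,x\tau)$ is a $q$-series with rational coefficients whose exponents are $\gg\|x\|$.
\end{lemma}

\begin{proof}
For a suitable $M$ the right hand side of \eqref{cone} is a rational function over $\Q$ of the variables $Q_i=e(t_i(z)/M)$. Its denominator is a product of polynomials in one variable. The left hand side is holomorphic on its connected domain of definition, so it equals this rational function everywhere. By \eqref{support} and Lemma \ref{lem:sum}, the function is regular along $Q_i=1$ and vanishes along $Q_i=0$ and $Q_i=\infty$. Now substitute $Q_i=q^{\tr(a^{(i)}x)/M}$.
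\end{proof}

For $j=1,\dots,d$ we put
\[
G_j=G_0(w)\log\frac v{|w_j|^2}+\sum_\eps\log(\eps_j^2)\,\Xi_\eps(w).
\]
It is tame because of the support of $\beta$. Choose $M$ such that $\Gamma(M)$ fixes $\phi$. By homogeneity and Lemma \ref{lem:sum}, the functions $S(G_j)$ and $E=S(G_0)=S(R_D)$ have weight $kd$ for $\Gamma(M)$. They are bounded by a power of $v+v^{-1}$, so they have moderate growth at all cusps. The function $E$ is holomorphic.

\begin{lemma}\label{lem:lower}
We have $\mathsf LS(G_j)=E_j$.
\end{lemma}

\begin{proof}
On functions of $w=x\tau+y$ and $v$, the operator $\mathsf L$ acts as
\[
v\sum_i(\bar w_i-w_i)\frac\partial{\partial\bar w_i}+v^2\frac\partial{\partial v}.
\]
It commutes with $U$, and $\mathsf L\log(v/|w_j|^2)=vw_j/\bar w_j$. The vector $\mathsf Lb$ is tangent to the hyperplane $\tr(bw)=1$. So Cartan's formula gives $\mathsf L(b^*\eta)=d\eta'$, where $\eta'$ is the pull-back of the contraction of $\eta$ with $\mathsf Lb$. The form $\eta'$ vanishes at $\theta=1$.

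Put $\Xi'_\eps=\int_{\{0\}\times\calB_\eps}\eta'$. Like $\beta$, it vanishes unless $|w_i|\asymp\|w\|$ for all $i$. Stokes' theorem yields
\[
\mathsf LG_0=\sum_\eps\big(\Xi'_\eps(\eps w)-\Xi'_\eps(w)\big),\qquad\mathsf L\Xi_\eps=-\Xi'_\eps-\int_{I\times\partial\calB_\eps}\eta'.
\]
Modulo coboundaries, $\log(v/|w_j|^2)\,\mathsf LG_0$ equals $\sum\log(\eps_j^2)\,\Xi'_\eps$. Therefore $\mathsf LG_j$ equals
\[
vG_0\,w_j/\bar w_j-\sum_\eps\log(\eps_j^2)\int_{I\times\partial\calB_\eps}\eta'
\]
modulo coboundaries. We have $\sum(\eps-1)\partial\calB_\eps=0$ in a free $\Z[U]$-module. The assignment $\eps-1\mapsto\log\eps_j^2$ is a homomorphism on the augmentation ideal modulo its square. Applying it shows that $\sum\log(\eps_j^2)\,\partial\calB_\eps$ vanishes in the coinvariants. So the last sum is a coboundary too, and the lemma follows from \eqref{Ej}.
\end{proof}

\subsection{The Fourier expansion}

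We write the computation for $j=1$. The identity
\[
\log\frac{Y^2}{y^2+Y^2}=\int_\R(e(ry)-1)\,e^{-2\pi|rY|}\frac{dr}{|r|}
\]
shows that the Fourier transform of $(y+iY)^{-k}\log\frac{Y^2}{y^2+Y^2}$ is $c_k\sgn(Y)\,\xi^{k-1}W(2\pi\xi Y)$, where for $T>0$
\begin{align*}
W(T)&=e^{-T}\int_0^\infty\big((1-r)_+^{k-1}+(1+r)^{k-1}e^{-2Tr}-2e^{-Tr}\big)\frac{dr}r,\\
W(-T)&=\int_1^\infty(1-r)^{k-1}e^{-T(2r-1)}\frac{dr}r.
\end{align*}
Here and below $r_+^e$ means $r^e$ for $r>0$ and $0$ otherwise. As $T\to\infty$ we have
\begin{equation}\label{Wasy}
e^TW(T)=\log(T/2)+\gamma-H_{k-1}+o(1),\qquad W(-T)=O(e^{-T}).
\end{equation}

\begin{lemma}\label{lem:orbit}
Let $z=x\tau$ with $x\neq0$, or let $x=0$ and $z\in i\R^d_{>0}$. With $Y=\Im z$ we have
\begin{align*}
\sum_{\alpha\in U}S(G_1;\alpha x,\alpha z)={}&\sgn\norm(Y)\sum_\xi\hat\phi(x,\xi)\norm(\xi)^{k-1}e(\tr\xi\Re z)\,W(2\pi\xi_1Y_1)\prod_{j>1}e^{-2\pi\xi_jY_j}\\
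&-\sum_{\alpha\in U}\log\frac{(\alpha_1Y_1)^2}v\,S(R_D;\alpha x,\alpha z),
\end{align*}
where $\xi$ is subject to $\xi_jY_j>0$ for $j>1$.
\end{lemma}

\begin{proof}
Apply $S(\,\cdot\,;\alpha x,\alpha z)$ to \eqref{stokes}, multiply by $\log((\alpha_1Y_1)^2/v)$, and sum over $\alpha$. All sums converge absolutely by Lemma \ref{lem:sum}. The right hand side becomes
\[
-\sum_\eps\log(\eps_1^2)\sum_\alpha S(\Xi_\eps;\alpha x,\alpha z).
\]
This gives the claim with the first line replaced by $c_k^{-d}\sum_\alpha\sum_\xi\hat\phi(x,\xi)\hat g_\alpha(\xi)$, where
\[
g_\alpha(y)=\beta(\alpha w)\norm(w)^{-k}\log(Y_1^2/|w_1|^2),\qquad w=y+z.
\]
Each $y$ lies in the support of boundedly many $g_\alpha$. A derivative of $g_\alpha$ of order $r_j$ in $y_j$ is $O(\log(2+|w_1|)\prod|w_j|^{-k-r_j})$, uniformly in $\alpha$. Integration by parts gives $\sum_\alpha|\hat g_\alpha(\xi)|\ll|\norm(\xi)|^{-1}(1+\|\xi\|)^{-A}$ for every $A$. Since $|\norm(\xi)|\gg1$ on the support of $\hat\phi$, we may sum over $\alpha$ first and use \eqref{partition}.
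\end{proof}

\begin{lemma}\label{lem:const}
We have
\[
S(G_1;0,0)=b_0\log v+2b_0(\log2\pi+\gamma-H_{k-1})-2\,\frac{\partial\zeta}{\partial s_1}(1-k,\psi,D).
\]
\end{lemma}

\begin{proof}
We may take $v=1$. The function $K(Y)=S(G_1;0,iY)$ is continuous and rapidly decreasing on $\R^d$. Put $\Gamma_*(s)=(2\pi)^{-s}\Gamma(s)$. Then
\[
\Gamma_*(s)^{-d}\int_{\R^d_{>0}}K(Y)\norm(Y)^{s-1}dY
\]
tends to $K(0)$ as $s\downarrow0$. By Lemma \ref{lem:orbit} and \eqref{cone} it equals
\begin{equation}\label{mellin}
m_+(s)\zeta^+(s)+m_-(s)\zeta^-(s)-2\frac{\Gamma_*'}{\Gamma_*}(s)\,\zeta^+(s)-2\frac{\partial\zeta}{\partial s_1}(s+1-k,\psi,D),
\end{equation}
first for large $s$ and then by continuation. Here $\zeta^\pm(s)=\zeta^\pm(s,\psi)$ is the sum of the terms $\psi(\xi)\norm(\xi)^{k-1}|\norm(\xi)|^{-s}$ over the $\xi$ modulo $U$ with signs $(\pm,+,\dots,+)$, and
\begin{align*}
m_+(s)&=\int_0^\infty\big((1-r)_+^{k-1}+(1+r)^{k-1}(1+2r)^{-s}-2(1+r)^{-s}\big)\frac{dr}r,\\
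m_-(s)&=\int_1^\infty(1-r)^{k-1}(2r-1)^{-s}\frac{dr}r.
\end{align*}
The functions $\zeta^\pm$ are holomorphic at $0$, and $\zeta^+(0)=b_0$.

For $k=1$ we have $m_\pm(s)=\mp1/s-\log2+O(s)$. For general $k$ the polar parts at $0$ are the same. With the polynomial $P(r)=((1+r)^{k-1}-1)/r$, the difference $m_+-m_-$ exceeds its value for $k=1$ by
\[
-\int_{-1}^0P(r)\,dr+\int_{\R\smallsetminus[-1,0]}P(r)|1+2r|^{-s}dr.
\]
The continuation of the second term to $s=0$ equals the first term, which is $-H_{k-1}$. Hence $m_+-m_-=-2/s-2H_{k-1}+O(s)$. Also $\Gamma_*'/\Gamma_*=-1/s-\gamma-\log2\pi+O(s)$. As \eqref{mellin} stays bounded, we get $(\zeta^++\zeta^-)(0)=0$, and $K(0)$ is the claimed value plus $(\zeta^++\zeta^-)'(0)$.

It remains to show that this derivative vanishes. The argument just given applies to each summand $\psi^0_t$ of $\psi$, so $(\zeta^++\zeta^-)(0,\psi^0_t)=0$. Moreover, $|t|^{-s}\zeta^\pm(s,\psi^0_t)$ depends only on the ray class of $t$. If $\alpha\in F$ has signs $(-,+,\dots,+)$, the parity of $\chi$ gives
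\[
|t\alpha|^{-s}\zeta^-(s,\psi^0_{t\alpha})=-|t|^{-s}\zeta^+(s,\psi^0_t).
\]
Thus $\sum_t|t|^{-s}(\zeta^++\zeta^-)(s,\psi^0_t)=0$ identically. Differentiating at $s=0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eis}]
For $m\in F^\times$ let $b(m)$ be the sum of $\hat\phi(x,\xi)\sgn\norm(x)\norm(\xi)^{k-1}$ over the finitely many $U$-orbits of pairs with $x\xi=m$. These numbers are rational, supported on a lattice, and of polynomial growth. The proof of Lemma \ref{lem:orbit} without the logarithms gives $E=b_0+\sum_{m\gg0}b(m)q^{\tr m}$. The lemma itself gives
\begin{align*}
S(G_1)={}&S(G_1;0,0)+\sum_{m_2,\dots,m_d>0}b(m)\,e^{2\pi m_1v}W(2\pi m_1v)\,q^{\tr m}\\
&-(E-b_0)\log v-\sum_{x\neq0}\log(x_1^2)\,S(R_D;x,x\tau).
\end{align*}
The same holds at every $\sigma_j$, with the same $b(m)$ and $R_D$. We put
\[
\calE_j=S(G_j)-(\log\pi+\gamma-H_{k-1})E.
\]
Then $\mathsf L\calE_j=E_j$ by Lemma \ref{lem:lower}. Lemmas \ref{lem:const} and \ref{lem:shintani} give the stated constant term, with some $(a_j(0))_j\in\calL$. Define the other coefficients by
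\[
\sum_{\nu>0}a_j(\nu)q^\nu=\sum_{m\gg0}b(m)\log(m_j)\,q^{\tr m}-\sum_{x\neq0}\log(x_j^2)\,S(R_D;x,x\tau).
\]
They lie in $\calL$ by Lemma \ref{lem:rational}. The estimate for the remainder follows from \eqref{Wasy}. Indeed, only finitely many totally positive $m$ in the lattice have $\tr m\leq\nu_0$, and the other $m$ with $\tr m\leq\nu_0$ which occur at $\sigma_j$ satisfy $\|m\|\ll|m_j|+1$.
\end{proof}

\section{Spaces of even dimension}\label{sect:even}

Let $V$ have dimension $2k$, and let $\chi=\chi_V$. For $\varphi\in S(V(\hat F))$ let $\theta_j(\tau,\varphi)$ be the Siegel theta function of $V^{(j)}$, restricted to the diagonal in $\tau$. It is a function on $X_j$, and it equals $\varphi(0)v+O(v\,e^{-cv})$ as $v\to\infty$ away from the special divisors.

\subsection{The Siegel--Weil formula}

\begin{lemma}\label{lem:sw}
There are data $\fp,\fp',\phi^0$ as in Section \ref{sect:eis} with $b_0\neq0$, and a $\Q$-valued $\varphi$ with $\varphi(0)=b_0$, such that the mean of $\theta_j(\tau,\varphi)$ over $X_j$ is $E_j(\tau)$ for all $j$.
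\end{lemma}

\begin{proof}
For a finite place $v$ let $I_v$ be the representation of $\SL_2(F_v)$ unitarily induced from $\chi_v|\cdot|^{k-1}$. We have the Siegel--Weil map and the Godement map
\[
\lambda_v(\varphi_v)(g)=(g\varphi_v)(0),\qquad\mu_v(\phi_v)(g)=\int_{F_v^\times}\phi_v((0,t)g)\chi(t)|t|^kd^\times t
\]
to $I_v$. The second is onto, as one sees from functions supported on primitive vectors.

Both maps are defined over $\Q$ in the following sense. The group acts on $\varphi_v$ and on $\hat\phi_v$ through Weil representations of even dimensional spaces. An automorphism of $\C$, acting on values, conjugates either representation by $\operatorname{diag}(a,1)$, where $a$ is the cyclotomic character. Both maps are matrix coefficients for a rational functional, after scaling $\mu_v$. For $\mu_v$ this is the invariant functional on $\hat\phi_v(0,\cdot)$, which is unique up to a scalar. So the two maps commute with one and the same semilinear action of $\operatorname{Aut}(\C)$ on $I_v$. A fixed vector in either image thus comes from a $\Q$-valued $\varphi_v$ or $\hat\phi_v$, respectively.

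Choose odd $p,p'$ at which $V$ is unimodular, with $\chi(\fp)=1$, and with $\chi(\fp')=-1$ if $k=1$. For $v\neq\fp,\fp'$ let $\varphi_v$ be the characteristic function of a lattice, unimodular when possible. Choose $\hat\phi^0_v$ rational with $\mu_v(\phi^0_v)$ a non-zero multiple of $\lambda_v(\varphi_v)$. At the unramified places we take $\phi_v^0=\one_{\calO_v^2}$.

At $\fp$ and $\fp'$ the function $\phi^0_v$ is prescribed by \eqref{components}. There the spherical vector generates $I_v$, so $\lambda_v$ is onto, except when $k=1$ and $v=\fp'$. In that case $I_v$ is the direct sum of the images for the two binary spaces with character $\chi_v$. We choose $\varphi_v$ rational with $\lambda_v(\varphi_v)$ equal to $\mu_v(\phi_v^0)$, or to its component in the image of $\lambda_v$.

By uniqueness of the invariant functional, $b_0$ is a non-zero multiple of the product of the values $\mu_v(\phi_v^0)(1)$ at $\fp$, $\fp'$ and the ramified places. At $\fp$ and $\fp'$ these are non-zero multiples of $1-p^k$ and $1-\chi(\fp')p'^{1-k}$, and at the other places of $\varphi_v(0)=1$. Hence $b_0\neq0$.

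Unfolding the integral over $t$ shows that $E_j$ is a constant multiple of the Eisenstein series with finite section $\otimes\mu_v(\phi^0_v)$. In the weights considered here, the Eisenstein series of every holomorphic section is regular at the point $k-1$, since $d>1$ excludes weight zero. For $k=1$ the second component at $\fp'$ gives an incoherent series, which vanishes at the centre, see \cite{Ku1}. The Siegel--Weil formula for the anisotropic space $V^{(j)}$ says that the remaining series is a constant multiple of the mean of $\theta_j(\tau,\varphi)$, see \cite{KR} and \cite[Section 4]{BY}. Comparing the coefficients of $v$ as $v\to\infty$, we see that $\varphi(0)\neq0$ and that the ratio is $b_0/\varphi(0)\in\Q^\times$. We absorb it into $\varphi$.
\end{proof}

\subsection{Restriction of Borcherds products}

The rational quadratic space $(V,\tr Q)$ has signature $(2kd-2,2)$. Let $\mathcal M$ be its Shimura variety over $\Q$. We use \cite[Theorem A]{HM} in the following form. Let $f$ be a weakly holomorphic elliptic modular form of weight $2-kd$ for the dual Weil representation of an even lattice in this space, with sufficiently divisible integral coefficients $c_f(\nu,\mu)$. Let $\Theta^{\mathrm{reg}}(f)$ be Borcherds' regularized theta integral. Then there is a rational section $\Psi$ of $\omega^{c_f(0,0)}$ on $\mathcal M$, defined over $\Q$ and with divisor supported on special divisors, such that
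\begin{equation}\label{hm}
-\log\|\Psi\|^2=\Theta^{\mathrm{reg}}(f)-c_f(0,0)\log(2\pi e^\gamma).
\end{equation}
The last term converts the metric $-(Z,\bar Z)/4\pi e^\gamma$ of \cite{HM} into ours.

\begin{proposition}\label{prop:even}
If $k=1$, then $h(V)\equiv-\Lambda(1,\chi_V)$. If $k\geq2$, there are finitely many totally positive $m_i$ and rational numbers $r_i$ with sum $1$ such that
\[
h(V)-\sum_ir_i\,h(V_{m_i})\equiv-\Lambda(k,\chi_V).
\]
\end{proposition}

\begin{proof}
Take $\phi^0$ and $\varphi$ from Lemma \ref{lem:sw}. Choose an even $\Z$-lattice such that $\varphi$ is a function on its discriminant group. Let $M\geq3$ be a multiple of its level for which Theorem \ref{thm:eis} holds.

The space $M_{kd}(\Gamma(M))$ has a basis with rational $q$-expansions and contains no non-zero constant. So the constant term is a rational linear combination of finitely many higher coefficients on this space. By Serre duality there is a weakly holomorphic form $f_0$ of weight $2-kd$ for $\Gamma(M)$ which vanishes at all cusps other than $\infty$, and which has a rational polar part and constant term $1$ at $\infty$. Put
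\[
f=\frac1{2M}\sum_{g\in\Gamma(M)\bs\SL_2(\Z)}(f_0\,\varphi)|g,
\]
using the slash operator for the dual Weil representation. The coefficients of $f$ of non-positive index are rational, and $c_f(0,0)=b_0$. They determine $f$, since the weight is not positive. So by \cite{McG} a multiple of $f$ has integral coefficients. Taking a root, we obtain $\Psi$ as in \eqref{hm} as a section of a $\Q$-line bundle.

Pull back along the finite morphism $X\to\mathcal M_F$ given by restriction of scalars. It respects $\omega$ and its metrics, and the theta kernel of $\mathcal M$ restricts to $\theta_j$ on $X_j$. No non-zero vector of $V^{(j)}$ is orthogonal to all planes in a component of $\D_j$. So $\Psi$ restricts to a non-zero rational section on each component of $X$, with divisor supported on special divisors. Almost everywhere on $X_j$ we have
\[
\Theta^{\mathrm{reg}}(f)=\lim_{T\to\infty}\Big(\frac1M\int_{\mathcal F_T}f_0(\tau)\,\theta_j(\tau,\varphi)\frac{du\,dv}{v^2}-b_0\log T\Big),
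\]
where $\mathcal F_T$ is a fundamental domain for $\Gamma(M)$ truncated at height $T$ at all cusps. The error at height $T\geq1$ is at most
\[
\sum_{\lambda\neq0}|c_f(-\tr Q(\lambda),h^{-1}\lambda)|\int_1^\infty e^{4\pi vQ(\lambda_z)}\frac{dv}v.
\]
This is integrable on the compact space $X_j$, because $c_f(\nu,\mu)=O(e^{A\sqrt{|\nu|}})$ for some $A$ and the singularities are logarithmic. So we may average over $X_j$ before taking the limit, which replaces $\theta_j$ by $E_j=\mathsf L\calE_j$.

Now apply Stokes' theorem. Only the cusp $\infty$ contributes in the limit, and Theorem \ref{thm:eis} gives
\begin{align*}
\Av_X\Theta^{\mathrm{reg}}(f)&=\lim_{T\to\infty}\Big(\frac1M\int_0^M(f_0\calE_j)(u+iT)\,du-b_0\log T\Big)_j\\
&\equiv b_0\big(\log\pi+\gamma-2\Lambda(k,\chi)\big).
\end{align*}
By \eqref{hm} we get $-\Av_X\log\|\Psi\|\equiv-b_0\Lambda(k,\chi)$. The claim follows from \eqref{induction} after division by $b_0$.
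\end{proof}

\begin{corollary}\label{cor:square}
If $V$ has dimension $4k$ and square determinant, then $h(V)-h(V_m)\equiv-\Lambda(2k,1)$ for every totally positive $m$.
\end{corollary}

\begin{proof}
The forms $Q$ and $mQ$ have the same signatures, determinant, and Hasse invariants, so they are isometric. By Witt's theorem, $V_m$ is isometric to $V_1$ scaled by $m$. Hence $h(V_m)$ does not depend on $m$, by Lemma \ref{lem:height}.
\end{proof}

\section{Spaces of odd dimension}\label{sect:odd}

\subsection{Shimura curves}

\begin{lemma}\label{lem:curve}
If $\dim V=3$, then $h(V)\equiv-2\Lambda(2,1)$.
\end{lemma}

\begin{proof}
After a totally positive scaling, $V$ is the space of trace zero elements of a quaternion algebra $B$ with its reduced norm. The isogeny $\SO(B)\to\SO(V)\times\SO(V)$ makes each geometric component of $X_B$ a finite cover of a product of two components of $X_V$.

Let $\iota$ be the main involution. For isotropic $Z$ in the complexification of $B$, the endomorphism $A_Z:y\mapsto ZyZ^\iota$ of the complexification of $V$ is the tensor product of two isotropic vectors. We have $\tr(A_Z\,{}^t\!A_{Z'})=(Z,Z')^2$. So $Z^{\otimes2}\mapsto A_Z$ is an $F$-rational isometry of $\omega^2$ onto the pull-back of $\omega\boxtimes\omega$.

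If the two curves have degrees $e$ and $e'$, then $\omega\boxtimes\omega$ has degree $2ee'$ on their product. By multilinearity and Lemma \ref{lem:height}, its triple Deligne pairing gives $6ee'h(V)$. Hence $h(B)\equiv\frac32h(V)$. Since $V$ is the orthogonal complement of $1$ in $B$, Corollary \ref{cor:square} gives $\frac12h(V)\equiv-\Lambda(2,1)$.
\end{proof}

\subsection{A comparison of periods}

From now on $\dim V=2k+1$ with $k\geq2$. After a totally positive scaling we may write $V=V_0\oplus F$, with $Q(\lambda_0,t)=Q(\lambda_0)+t^2$. Choose a totally positive definite space $W$ with the same dimension and determinant as $V_0$, and put $V'=V_0\oplus W$. Then $V'$ has signature \eqref{sig}, dimension $4k$, and square determinant.

Let $Y$ be the Shimura variety of $V_0$, which maps to $X_V$. Let $Y'$ be the Shimura variety of $\SO(V_0)\times\SO(W)$, which maps to $X_{V'}$. For a product level it is a finite union of copies of $Y$.

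Let $\varphi\in S(V(\hat F))$ and $\varphi'\in S(V'(\hat F))$ have non-negative rational values. For $t\in F\smallsetminus\{\pm1\}$ write $a=(1-t)/2$ and $b=(1+t)/2$, and put
\[
O(t)=\int_{Q(\lambda_0)=4ab}\varphi(\lambda_0,t),\qquad O'(t)=\int_{Q(\lambda_0)=a}\int_{Q(\lambda_W)=b}\varphi'(\lambda_0,\lambda_W).
\]
The integrals are over finite adelic points, with respect to the products of the local fibre measures $d\lambda/dQ$.

\begin{definition}
We say that $\varphi$ and $\varphi'$ \emph{match} if the following conditions hold.
\begin{enumerate}
\item[(i)] The functions $O$ and $O'$ are even, and they are positive multiples of each other.
\item[(ii)] Neither $\varphi$ nor $\varphi'$ vanishes identically on the quadric $Q=1$. On this quadric $\varphi$ vanishes where $\lambda_0=0$, and $\varphi'$ vanishes where $\lambda_0=0$ or $\lambda_W=0$.
\end{enumerate}
\end{definition}

By (ii), the numbers $w(1,\varphi)$ and $w(1,\varphi')$ are positive, and the divisors meet $Y$ and $Y'$ properly. We put
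\[
\Delta(\varphi)=\frac{(\Av_Y-\Av_{X_V})\,\Phi(1,\varphi)}{w(1,\varphi)},\qquad\Delta(\varphi')=\frac{(\Av_{Y'}-\Av_{X_{V'}})\,\Phi(1,\varphi')}{w(1,\varphi')}.
\]

\begin{theorem}\label{thm:transfer}
If $\varphi$ and $\varphi'$ match, then $\Delta(\varphi)=2\Delta(\varphi')$ in $\R^d$.
\end{theorem}

The proof needs an archimedean identity. Let $g_s$ and $g'_s$ be the functions \eqref{gs} for $n=2k-1$ and $n=4k-2$, respectively. For real $t\neq\pm1$ and $b=(1+t)/2$ put
\begin{align*}
J(t,s)&=(k-1)\int_0^\infty g_s(R)\,(1+R-t^2)_+^{k-2}\,dR,\\
J'(t,s)&=(k-1)\,(4b)_+^{k-1}\int_0^\infty g'_s(R)\,(1+R-b)_+^{k-2}\,dR.
\end{align*}

\begin{lemma}\label{lem:arch}
The function
\[
J(t,s)-\frac{\Gamma(1+2s)}{\Gamma(1+s)}\big(J'(t,2s)+J'(-t,2s)\big)
\]
vanishes at $s=0$. It is $O(t^{-2})$ as $|t|\to\infty$, uniformly for $0\leq s\leq1$.
\end{lemma}

\begin{proof}
By symmetry and continuity we may assume $t>0$. The leading term of the hypergeometric series gives
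\begin{align*}
J(t,s)&=\frac{\Gamma(k)\Gamma(\frac12+s)}{\Gamma(k+\frac12+2s)}\,t^{-1-2s}+O(t^{-2}),\\
J'(t,2s)&=4^{k-1}\frac{\Gamma(k)\Gamma(k+2s)}{\Gamma(2k+4s)}\,(t/2)^{-1-2s}+O(t^{-2}),
\end{align*}
while $J'(-t,2s)=0$ for $t>1$. The estimate follows from the duplication formula.

For $s=0$ we insert the integral for $g_0$ and obtain
\begin{align*}
J(t,0)&=\int_1^\infty\big((u-t^2)_+^{k-1}-(1-t^2)_+^{k-1}\big)\frac{u^{1/2-k}\,du}{u-1},\\
J'(t,0)&=(4b)_+^{k-1}\int_1^\infty\big((u-b)_+^{k-1}-(1-b)_+^{k-1}\big)\frac{u^{1-2k}\,du}{u-1}.
\end{align*}
Substitute $u=t^2/x^2$ in the first integral and $u=(1+t)/(1+x)$ in the second, and put $P(x)=(1-x^2)^{k-1}$. For $t>1$ both become $\int_{-1}^1P(x)(t-x)^{-1}dx$. For $0<t<1$ we find
\begin{align*}
J(t,0)&=\int_{-t}^t\frac{P(x)-P(t)}{t-x}\,dx+(2H_{2k-2}-H_{k-1})P(t),\\
J'(\pm t,0)&=\int_{-1}^{\pm t}\frac{P(x)-P(t)}{\pm t-x}\,dx+H_{2k-2}P(t).
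\end{align*}
Therefore
\[
J'(t,0)+J'(-t,0)-J(t,0)=\int_t^1\big(P(x)-P(t)\big)\frac{2x\,dx}{x^2-t^2}+H_{k-1}P(t).
\]
The substitution $1-x^2=(1-t^2)y$ turns the integral into $P(t)\int_0^1\frac{y^{k-1}-1}{1-y}dy=-H_{k-1}P(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
We use Siegel's formula in the following form, see \cite{We}. Let $V_*$ be anisotropic of dimension at least $4$, let $c\in F^\times$, and let $g\geq0$ be measurable on $V_*(\A_F)$. Then the mean of $\sum_{Q(\lambda)=c}g(h^{-1}\lambda)$ over $\SO(V_*)(F)\bs\SO(V_*)(\A_F)$ is the integral of $g$ over the adelic quadric $Q=c$, up to a factor depending only on the choice of Haar measure on $V_*(\A_F)$.

We apply this to $V_0$ and $W$ and treat the first coordinate. The others are the same. The terms with $t=\pm1$ are absent by (ii). Up to constants, a definite real place $\sigma_j$ contributes $(c_j)_+^{k-1}$. At the indefinite place, a function $g(R)$ of $R=-Q(\lambda_z)$ contributes $\int_0^\infty g(R)(c_1+R)_+^{k-2}dR$. Put
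\[
A(t)=O(t)\prod_{j>1}(1-t_j^2)_+^{k-1}\geq0.
\]
By (i) this function is even, and there are constants $C_1,C_2>0$ such that for $s>0$
\[
\big(\Av_Y\Phi(1,\varphi,s)\big)_1=C_1\sum_{t}A(t)J(t_1,s),\qquad\big(\Av_{Y'}\Phi(1,\varphi',s)\big)_1=C_2\sum_{t}A(t)J'(t_1,s).
\]
Only finitely many $t$ with $A(t)\neq0$ have $t_1$ in a given bounded set. The convergence for $s=1/2$ shows that $\sum A(t)(1+|t_1|)^{-2}<\infty$. So Lemma \ref{lem:arch} and dominated convergence give, as $s\downarrow0$,
\[
\big(\Av_Y\Phi(1,\varphi,s)\big)_1=\frac{2C_1}{C_2}\big(1-\gamma s+O(s^2)\big)\big(\Av_{Y'}\Phi(1,\varphi',2s)\big)_1+o(1).
\]
By Section \ref{sect:green} we may take Laurent coefficients under the means. The residues give $w(1,\varphi)=(C_1/C_2)\,w(1,\varphi')$. The constant terms then give
\[
\frac{\Av_Y\Phi(1,\varphi)}{w(1,\varphi)}=2\,\frac{\Av_{Y'}\Phi(1,\varphi')}{w(1,\varphi')}-\gamma.
\]
By \eqref{mean} the normalized means over $X_V$ and $X_{V'}$ are $\gamma-\frac2{2k-1}$ and $\gamma-\frac1{2k-1}$. They satisfy the same relation, and we subtract.
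\end{proof}

\subsection{Matching functions}

\begin{proposition}\label{prop:match}
There are finitely many matching pairs $(\varphi_i,\varphi_i')$ and rational numbers $c_i$ with sum $1$ such that
\[
\sum_ic_i\frac{Z(1,\varphi_i)}{w(1,\varphi_i)}=\omega,\qquad\sum_ic_i\frac{Z(1,\varphi'_i)}{w(1,\varphi'_i)}=\omega
\]
in the rational Picard groups of $X_V$ and $X_{V'}$, respectively.
\end{proposition}

\begin{proof}
Fix lattices in $V_0$ and $W$. Together with $\calO_F\subset F$ they give lattices $M\subset V$ and $M'\subset V'$. Let $\Sigma$ be the set of finite places which divide $2$ or at which these lattices are not unimodular. We construct factorizable functions, and write $O_v,O_v'$ for the local integrals.

For $v\in\Sigma$ choose a non-empty compact open set $T_v=-T_v$ in $F_v\smallsetminus\{\pm1\}$. On both quadrics $Q=1$ the invariant $t$ is a submersion over $F_v\smallsetminus\{\pm1\}$. It is onto this set, since $V_0$ and $W$ have dimension at least $4$. Take non-negative rational functions whose restrictions to the quadrics are supported over $T_v$ and have positive fibre integrals there. Divide them by these integrals, which are locally constant and rational up to a constant factor. We obtain $\varphi_v$ and $\varphi_v'$ for which $O_v$ and $O_v'$ are multiples of $\one_{T_v}$. This also ensures the vanishing conditions in (ii).

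Let $v\notin\Sigma$ have residue cardinality $q_v$. Put $\beta_v=\chi_{V_0}(v)q_v^{1-k}$ and $[e]=1+\beta_v+\dots+\beta_v^e$, with $[e]=0$ for $e<0$. For the lattices in $V_0$ and in $W$, the local density of vectors of norm $c$ is $(1-\beta_v/q_v)[\ord c]$. Since $a+b=1$, we have $\min(\ord a,\ord b)=\min(0,\ord t)$. The identity $[A][B]=\sum_{r=0}^{\min(A,B)}\beta_v^r[A+B-2r]$ thus gives, for $i\geq0$,
\begin{equation}\label{fl}
[\ord a+2i]\,[\ord b+2i]=\sum_{e=0}^{2i}\beta_v^{2i-e}\,\one_{\ord t\geq-e}\,[\ord(4ab)+2e].
\end{equation}
Both sides are even in $t$. The case $i=0$ says that $\one_{M_v}$ and $\one_{M'_v}$ have proportional local integrals. This yields a matching pair $(\varphi_0,\varphi'_0)$.

Choose a prime $\fq=(\varpi)\notin\Sigma$, of norm $q$, with $\varpi$ totally positive and close to $1$ at $\Sigma$. Then $\chi_{V_0}(\fq)=1$, and scaling by $\varpi$ changes only the components of $\varphi_0$ and $\varphi'_0$ at $\fq$. Replacing a lattice of rank $2k$ by its multiple by $\varpi^{-e}$ replaces $[\ord c]$ in the density by $q^{e(2k-2)}[\ord c+2e]$. So by \eqref{fl} the functions
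\[
\varphi_i(\lambda)=\sum_{e=0}^{2i}q^{e(1-k)}\varphi_0(\varpi^e\lambda),\qquad\varphi_i'(\lambda)=\varphi_0'(\varpi^i\lambda)
\]
match for every $i\geq0$. They are invariant under fixed level subgroups, and
\[
Z(1,\varphi_i)=\sum_{e=0}^{2i}q^{e(1-k)}Z(\varpi^{2e},\varphi_0),\qquad Z(1,\varphi'_i)=Z(\varpi^{2i},\varphi'_0).
\]

Let $\ell$ be the dimension of $V$ or $V'$. By \cite[Theorem 7.1]{Br}, the classes $Z(m,\varphi_0)-w(m,\varphi_0)\omega$ are the coefficients of a Hilbert cusp form of parallel weight $\ell/2$ with values in the Picard group. So they span a finite dimensional $\Q$-vector space, and for $m=\varpi^{2e}$ they are $O(q^{e\ell/2})$ by Hecke's bound. On the other hand, the Eisenstein coefficient $w(\varpi^{2e},\varphi_0)$ is $\gg q^{e(\ell-2)}$. Indeed, it is a fixed multiple of $q^{e(\ell-2)}$ times the local density at $\fq$, and the primitive vectors alone bound this density from below. The same holds for $\varphi_0'$. Consequently,
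\[
\frac{Z(1,\varphi_i)}{w(1,\varphi_i)}-\omega=O(q^{(3-2k)i}),\qquad\frac{Z(1,\varphi'_i)}{w(1,\varphi'_i)}-\omega=O(q^{(2-2k)i}).
\]
As $k\geq2$, these pairs form a sequence of rational points tending to $0$ in a finite dimensional real vector space. Their affine span is closed and defined over $\Q$. Hence $0$ is a rational affine combination of finitely many of them.
\end{proof}

\begin{proposition}\label{prop:odd}
Let $k\geq2$. Assume that all spaces of signature \eqref{sig} and dimension $2k-1$ have the same height $h_{2k-1}$. Then $h(V)\equiv h_{2k-1}-2\Lambda(2k,1)$ for every such space $V$ of dimension $2k+1$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:constant} to the two divisors of Proposition \ref{prop:match}, and restrict the resulting sections to $Y$ and $Y'$. The divisors of the restrictions are supported on special divisors for $V_0$, whose components have height $h_{2k-1}$. The components of $Z(1,\varphi_i)$ have height $h(V_0)$ by Witt's theorem. Evaluating the means of the logarithms of the norms by \eqref{induction}, and using Corollary \ref{cor:square} for $V'$, we get
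\begin{align*}
\tfrac12\sum c_i\Delta(\varphi_i)&\equiv\big(h(V_0)-h_{2k-1}\big)-\big(h(V)-h(V_0)\big),\\
\tfrac12\sum c_i\Delta(\varphi'_i)&\equiv\big(h(V_0)-h_{2k-1}\big)+\Lambda(2k,1).
\end{align*}
By Theorem \ref{thm:transfer} the first line is twice the second. The terms $h(V_0)$ cancel, and the claim follows.
\end{proof}

\section{Rationality of the theta lift}\label{sect:main}

\begin{proof}[Proof of Theorem \ref{thm:height}]
For odd $\ell$ the formula follows by induction from Lemma \ref{lem:curve} and Proposition \ref{prop:odd}. For even $\ell$ it then follows from Proposition \ref{prop:even}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \cite[Theorem 6.8]{Br} we have $Z(f)=-B(f)\,\omega$ in $\Pic(X_1)_\Q$. So Proposition \ref{prop:constant} and \eqref{mean} show that (i) is equivalent to
\[
C\equiv\sum_{m,\mu}c(m,\mu)B(m,\mu)\Big(\gamma-\frac2n+2\big(h(V_m)-h(V)\big)\Big).
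\]
Only those $m$ which are represented by $V$ contribute. For odd $n$ the character of $V_m$ is $\chi_m$. Thus Theorem \ref{thm:height} gives $h(V_m)-h(V)\equiv\Lambda_m$ for both parities.
\end{proof}

Let $\widehat\Pic(X)$ be the group of line bundles on $X$ with metrics on all $X_j$, up to isometries defined over $F$. Let $\hat\omega$ be the class of $\omega$. Let $\hat Z(m,\mu)\in\widehat\Pic(X)\otimes\Q$ be the class of $Z(m,\mu)$ with the Green functions
\[
\Phi_j(f_{m,\mu})+B(m,\mu)\big(\gamma-2/n+2\Lambda_m\big)_j.
\]
It does not depend on the representative of $\Lambda_m$. We write $\mathfrak e_\mu$ for the characteristic function of $\mu+\hat L$, and $q^m=e(\tr m\tau)$ with $\tau$ in the product of $d$ upper half planes.

\begin{corollary}
Let $n\geq1$. Every $\Q$-linear map $\widehat\Pic(X)\otimes\Q\to\C$ takes
\[
-\hat\omega\,\mathfrak e_0+\sum_\mu\sum_{m\gg0}\hat Z(m,\mu)\,q^m\mathfrak e_\mu
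\]
to a Hilbert modular form of parallel weight $1+n/2$ for the Weil representation of $L$.
\end{corollary}

\begin{proof}
Add $\hat\omega$ times the Eisenstein series $\mathfrak e_0+\sum B(m,\mu)q^m\mathfrak e_\mu$. By Theorem \ref{thm:main} the sum pairs to zero with every weakly holomorphic Whittaker form with integral coefficients. By the criterion in the proof of \cite[Theorem 7.1]{Br}, its image is a cusp form.
\end{proof}

\section{Examples}

Let $B(f)=0$, so that the lift has weight zero. For even $n$ we may take $C=0$ in Theorem \ref{thm:main}. For odd $n$ the constant is
\[
C\equiv-2\sum_{m,\mu}c(m,\mu)B(m,\mu)\,\Lambda\big(\tfrac{n+1}2,\chi_m\big).
\]
On a Shimura curve, $\chi_m$ is the character of the CM field of the points of $Z(m,\mu)$. The $j$-th coordinate of $\Lambda(1,\chi_m)$ is computed from \eqref{Lp} with $s_i=0$ for $i\neq j$, and this restriction is a rational combination of Barnes zeta functions. So $e^{C_j}$ is a product of rational powers of values of Barnes' multiple gamma functions.

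Now let $F$ be Galois over $\Q$. Its automorphisms permute the choices in \eqref{Lambda}, so for even $k$ they fix $\Lambda(k,1)$. This class therefore equals its average, which gives
\[
\Lambda(k,1)\equiv\frac1d\,\frac{\zeta_F'(1-k)}{\zeta_F(1-k)}+\frac12H_{k-1}.
\]
For $F=\Q(\cos(2\pi/7))$, the curve of the triangle group $(2,3,7)$ considered in \cite[Section 8]{Br} thus has $h(V)\equiv-\frac23\zeta_F'(-1)/\zeta_F(-1)-1$. Every Shimura threefold of signature \eqref{sig} over the same field has
\[
h(V)\equiv-\frac23\Big(\frac{\zeta_F'(-1)}{\zeta_F(-1)}+\frac{\zeta_F'(-3)}{\zeta_F(-3)}\Big)-\frac{17}6.
\]

\end{document}
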